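\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{intro}{Theorem}
\renewcommand{\theintro}{\Alph{intro}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{recollection}[theorem]{Recollection}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{remark*}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\Sph}{\mathbb S}
\newcommand{\M}{\mathbb M}
\newcommand{\Mm}{\mathbb M_{\mathrm m}}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\Ga}{\mathbb G_{\mathrm a}}
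\newcommand{\OO}{\mathcal O}
\newcommand{\X}{\mathcal X}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\RR}{\mathcal R}
\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\Wbig}{W^{\mathrm{big}}}
\newcommand{\Syn}{\mathrm{Syn}}
\newcommand{\Nyg}{\mathcal N}
\newcommand{\Nyghat}{{\widehat{\mathcal N}}}
\newcommand{\AbMon}{\mathrm{AbMonStk}}
\newcommand{\Lotimes}{\otimes^{\mathrm L}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator*{\colim}{colim}

\title{Formal groups and the moduli of monoid stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
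Over any base ring, we classify the monoid stacks with zero which are presented by smooth connected monoid schemes and whose projective line has the cohomology of a $2$-sphere. They correspond to torsion circle-equivariant formal groups up to induction. In particular, formal groups with a section embed fully faithfully in monoid stacks. We also show that the $p$-adic ring structures on these monoid stacks are classified by the syntomification of $\Z_p$. This proves two conjectures of Lahoti and Manam, with the syntomification of the sphere defined in terms of equivariant formal groups.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A ring stack determines a cohomology theory for schemes. Its multiplicative monoid determines the restriction of that theory to toric varieties and monomial maps, which one can regard as a cohomology theory over $\mathbb F_1$. Lahoti and Manam \cite{LM} proved that the stack $\Z_p^\Syn$ of Drinfeld and Bhatt--Lurie \cite{Dr,Bh} embeds in the stack of ring stacks, and that membership in it depends only on the multiplicative monoid. They proposed to look for cohomology theories in two steps: find the monoid stacks, and then find all additions on them. In this paper we carry out the first step over $\Z$, and the second over $\Spf\Z_p$ and over $\Q$.

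An abelian monoid stack $\X$ has a projective line $\PP^1_\X=\X\sqcup_{\X^\times}\X$, glued along inversion. We call $\X$ a \emph{line} if it has a zero, it is locally the quotient of a smooth connected affine monoid scheme with zero by a locally free groupoid, and
\[ \RG(\PP^1_{\X_k},\OO)\simeq k\oplus k[-2] \]
at each geometric point $\Spec k$ of the base (Definition \ref{def:line}). No formal group appears in this definition, and the presenting monoid may have any dimension.

Let $\E$ be the moduli stack of circle-equivariant formal groups $(H,s)$ whose distinguished point $s$ has finite order on each fiber. The multiplicative monoid $\N^\times$ of positive integers acts on $\E$ by induction. In Section \ref{sec:fg} we attach an explicit monoid stack $\M(H,s)$ to each point of $\E$. Our main theorem is the following.

\begin{intro}[Theorem \ref{main}]\label{A}
The construction $(H,s)\mapsto\M(H,s)$ induces a fully faithful map
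\[ \E/\N^\times\longrightarrow\AbMon \]
of stacks over $\Z$. Its essential image consists exactly of the lines.
\end{intro}

The locus in $\E$ where $H$ is connected is the stack of one-dimensional formal groups with a section. This is $\Sph^\Nyghat$, the complete filtered prismatization of the sphere spectrum of Devalapurkar--Hahn--Raksit--Yuan \cite{DHRY}. We show that over it $\M(H,s)$ is the monoid stack attached to $\mathrm{TC}^-(\Sph[\N])$. Allowing $H$ to have $1$ or $p$ components gives a stack $\Sph^\Nyg$, and identifying these two loci gives a stack $\Sph^\Syn$ (Definition \ref{def:Ssyn}).

\begin{intro}[Theorem \ref{sphere}, {\cite[Conjecture 5.10]{LM}}]\label{B}
The maps from $\Sph^\Nyghat$ and from $\Sph^\Syn$ to the stack of abelian monoid stacks are fully faithful.
\end{intro}

\begin{intro}[Theorems \ref{padic} and \ref{rational}, {\cite[Conjecture 5.9]{LM}}]\label{C}
A ring stack over a $p$-nilpotent ring comes from $\Z_p^\Syn$ if and only if its multiplicative monoid is a line. Consequently $\Z_p^\Syn$ is the stack of ring structures on the universal monoid stack over $(\Sph^\Syn)_{\Spf\Z_p}$. Over a $\Q$-algebra, every line has a unique ring structure.
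\end{intro}

\begin{remark*}
The two conjectures refer to a decompletion of $\Sph^\Nyghat$ from \cite{DHRY}, which has not appeared; only the complete objects are defined in \cite[Recollection 5.6]{LM}. We prove that our construction agrees with the complete objects (Proposition \ref{TC}). For $\Sph^\Nyg$ and $\Sph^\Syn$ we use the moduli definition above, and we have not compared it with that of \cite{DHRY}. Theorem \ref{A}, the criterion in Theorem \ref{C}, and both conjectures over $\Sph^\Nyghat$ are independent of this choice.
\end{remark*}

\begin{remark*}
Drinfeld \cite{Dr2} obtained a formal group from the prismatization of $\Gm$ by Cartier duality, and Manam \cite{Ma} identified it with a Quillen formal group. In the other direction, Raksit attached a de Rham complex of the affine line to any formal group law. Devalapurkar--Misterka \cite{DM} studied it together with its divided powers and Poincar\'e lemma, and the corresponding monoid stack over $\Sph^\Nyghat$ is due to \cite{DHRY} (see \cite[Chapter 7]{Dev}). Our contribution is the converse: every line arises from a formal group, and we determine all isomorphisms between lines. The description of $\Z_p^\Syn$ in \cite{LM} assumes that the monoid stack is already known to come from $\Z_p^\Syn$. Theorem \ref{C} removes this assumption.
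\end{remark*}

The proof of Theorem \ref{A} occupies Section \ref{sec:monoids}. We first show by a graded Eilenberg--Moore argument that any one-parameter submonoid $\Mm\to\X$ joining $1$ to $0$ is a flat cover. Its \v Cech groupoid is the Rees construction of a filtered commutative group scheme. The cohomology of $\PP^1_\X$ forces the Cartier dual of this group to be an equivariant formal group, and determines the filtration. For full faithfulness one has to extend homomorphisms from unit groups to monoids, which is the difficulty pointed out in \cite{LM}. We do this by computing weights on the fiber over $0$.

Section \ref{sec:sphere} deduces Theorem \ref{B}. In Section \ref{sec:rings} we extend $\Mm\to\X$ to the big Witt vectors when $\X$ is a ring. The strategy is that of \cite{LM}, where it is credited to Lurie. Their argument uses a cover by perfected Witt vectors, and we use descent by Demazure operators instead, which works over $\Z$. We then apply their results on passable $W$-modules and their full faithfulness theorem. Section \ref{sec:complements} shows that lines are stable under flat deformation.

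\subsection*{Conventions}
Rings, monoids and group schemes are commutative, and base rings are classical. Stacks are accessible fpqc sheaves of anima, and ``locally'' refers to the fpqc topology on the base. A \emph{monoid stack}, resp.\ \emph{ring stack}, is a model in stacks of the algebraic theory of commutative monoids, resp.\ rings; the former are the abelian monoid stacks of \cite{LM}. A surjection of monoid stacks is thus equivalent to its \v Cech nerve, which is a groupoid in monoid stacks. All moduli stacks are valued in anima.

We write $\Mm=\Spec R[x]$ for the multiplicative monoid and $\psi_n$ for its $n$th power map. We write $W$ and $\Wbig$ for the $p$-typical and big Witt vectors.

An action of $\Mm$ on an affine scheme is an $\N$-grading of its ring of functions. A graded $R$-algebra is \emph{connected} if its weight $0$ part is $R$. An $\N$-graded module is \emph{weightwise finite} if it is finite projective over $R$ in each weight.

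A morphism of stacks is a \emph{locally free cover} if it is affine and faithfully flat, and its algebra of functions is a projective module after pullback to any affine scheme. This condition is fpqc local on the target \cite[Tag 05A9]{St}.

\section{Formal groups}\label{sec:fg}

\subsection{Equivariant formal groups}

\begin{recollection}[{\cite{CGK}, \cite[\S2.1]{HM}}]
A \emph{circle-equivariant formal group} over $R$ is a group $H=\Spf\OO_H$ in affine formal $R$-schemes with a point $s\in H(R)$, satisfying the following conditions Zariski locally on $R$. The ideal of the identity is generated by a nonzerodivisor $z$, called a \emph{coordinate}. The topology is defined by the finite products of the translates $z_i(h)=z(h-is)$, for $i\in\Z$.

Every field-valued point of $H$ is a multiple of $s$. The completion $\widehat H$ at the identity is an ordinary one-dimensional formal group.
\end{recollection}

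\begin{definition}
The \emph{order} of $(H,s)$ at a point of $\Spec R$ is the order of $s$ over the residue field. We let $\E(R)$ be the groupoid of circle-equivariant formal groups whose order is everywhere finite.
\end{definition}

\begin{remark}\label{basis}
Let $(H,s)\in\E(R)$. The loci $ns=0$ are constructible, so finitely many of them cover $\Spec R$. Hence $z(\ell s)$ is nilpotent for some $\ell>0$. Modulo $z_i$, each $z_{i+j\ell}$ is a multiple of $z(\ell s)$, so $z_i$ divides the product of sufficiently many of them. It follows that the elements $\zeta_n=z_0\cdots z_{n-1}$ already define the topology, and that
\begin{equation}\label{eq:basis}
\OO_H=\prod_{n\ge0}R\,\zeta_n .
\end{equation}
Conversely, suppose that $H$ is a group with a point $s$, that $z$ vanishes at the identity, that $z(\ell s)$ is nilpotent, and that \eqref{eq:basis} holds. Translating \eqref{eq:basis} by $ns$ shows that multiplication by $\zeta_n$ identifies $\OO_H$ with $\prod_{j\ge n}R\zeta_j$. Thus $z$ is a coordinate and $(H,s)\in\E(R)$.
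\end{remark}

\begin{construction}
For $d\ge1$, let $\ind_d(H,s)$ be the group $(H\times\Z)/\Z(s,-d)$ with the point $(0,1)$. (This is called coinduction in \cite{HM}.) The functor $\ind_d$ multiplies the order by $d$. If $(H,s)$ has constant order $m$, then $(H,s)=\ind_m(\widehat H,ms)$.
\end{construction}

\subsection{From formal groups to monoids}

Fix $(H,s)\in\E(R)$. Let $G$ be the Cartier dual of $H$, so that $\OO(G)$ is the continuous dual of $\OO_H$, and let $\chi:G\to\Gm$ be the character given by $s$. Let
\[ E_n=[0]+[s]+\dots+[ns]\subset H \]
be the divisor of $\zeta_{n+1}$, and put $F_n=\OO(E_n)^\vee\subset\OO(G)$. Then $F_0=R$, $\chi\in F_1$, and $\bigcup F_n=\OO(G)$. The submodule $\chi^jF_i$ consists of the functionals which kill the ideal $(z_j\cdots z_{j+i})$. Given a coordinate, we write $b_n\in F_n$ for the basis dual to the $\zeta_n$.

\begin{lemma}\label{filtration}
We have $F_iF_j\subset F_{i+j}$. The antipode sends $F_n$ to $\chi^{-n}F_n$, and
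\begin{equation}\label{eq:leibniz}
\Delta(F_n)\subset\sum_{i+j=n}\chi^jF_i\otimes F_j .
\end{equation}
\end{lemma}

\begin{proof}
Write $f'$, $f''$, $f^+$ for the pullbacks of $f\in\OO_H$ to $H\times H$ along the projections and the addition. We have $z^+_{i+j}\in(z'_i,z''_j)$, so by induction $\zeta_n^+$ lies in the ideal generated by the $\zeta'_i\zeta''_j$ with $i+j=n$. Hence $\zeta^+_{i+j+1}\in(\zeta'_{i+1},\zeta''_{j+1})$. This says that addition maps $E_i\times E_j$ to $E_{i+j}$, which is the first claim. The second holds because $h\mapsto ns-h$ preserves $E_n$. Finally, for $f\in F_n$ we have $\Delta f=\sum_{j\le n}f(\zeta_j\cdot-)\otimes b_j$, and $f(\zeta_j\cdot-)$ kills $(z_j\cdots z_n)$.
\end{proof}

\begin{construction}\label{constr}
Consider the action groupoid $\Mm\times G\rightrightarrows\Mm$, with source $x$ and target $y=\chi x$. It is a groupoid in monoid schemes. Put
\[ D=\bigoplus_{n\ge0}F_nx^n\subset\OO(G)[x],\qquad \Gamma=\Spec D . \]
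The ring $D$ contains $x$ and $y$, is locally free over $R[x]$ on the $b_nx^n$, and satisfies $D[1/x]=\OO(G)[x^{\pm1}]$. The rings of functions on the products and iterated fiber products of $\Gamma$ therefore inject into those for the action groupoid. By Lemma \ref{filtration}, the multiplication, inversion and composition of the action groupoid respect these subrings. Thus $\Gamma\rightrightarrows\Mm$ is a groupoid in monoid schemes. We define
\[ \M(H,s)=\Mm/\Gamma \]
and write $\tau:\Mm\to\M(H,s)$ for the quotient map, which is a locally free cover.
\end{construction}

If $\tau(ab)\simeq1$, then $ab$ is a value of $\chi$. Hence the preimage of $\M(H,s)^\times$ is $\Gm$, and $\M(H,s)^\times=\Gm/G$.

\begin{proposition}\label{cohomology}
Given a coordinate, $\RG(\M(H,s),\OO)$ is computed by the complex
\[ R[y]\longrightarrow R[y],\qquad y^n\longmapsto z(ns)\,y^{n-1}, \]
and $\RG(\PP^1_{\M(H,s)},\OO)\simeq R\oplus R[-2]$.
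\end{proposition}

\begin{proof}
The operator $f\mapsto f(z\cdot-)$ maps $F_n$ onto $\chi F_{n-1}$ with kernel $R$. Its composite with multiplication by $y^{-1}$ is therefore an $R[x]$-linear map $\nabla$ which fits in an exact sequence
\[ 0\to R[x]\to D\xrightarrow{\nabla}D\to0 . \]
Here $D$ is the pullback of $\tau_*\OO$ along $\tau$. Over $\Gm/G$ the map $\tau$ is a $G$-torsor, so both $\OO_H$ and $y^{-1}$ act on $\tau_*\OO$. Thus $\nabla$ is compatible with the descent datum after inverting $x$. Since $x$ is a nonzerodivisor in $D$, it is compatible everywhere. We obtain a resolution of $\OO$ by two copies of $\tau_*\OO$, whose global sections form the stated complex.

The same resolution computes $\RG(\Gm/G,\OO)$, with $R[y^{\pm1}]$ in place of $R[y]$. The element $y^{n-1}$ in degree $1$ has weight $n$. So restriction to the unit group is an equivalence in positive weights, and in weight $0$ it is the inclusion $R\to R\oplus R[-1]$. Inversion negates weights, and the last claim follows from the Mayer--Vietoris sequence.
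\end{proof}

\begin{remark}
Over a $p$-nilpotent ring one can complete $\Ga$ along the multiples of any element $t$. Then $z(ns)=nt$, and the complex is the Rees construction of the Hodge-filtered de Rham complex. If $q^\ell-1$ is nilpotent, one can complete $\Gm$ along the powers of $q$, and $z(ns)=q^n-1$. In order $1$ we recover Raksit's complex \cite{DM}, with its differential multiplied by $z(s)$.
\end{remark}

\section{Monoids}\label{sec:monoids}

\subsection{Lines}

A \emph{zero} of a monoid stack $\X$ over $R$ is a point of $\X(R)$ such that multiplication by it is isomorphic to a constant map. Any two zeros are isomorphic. A homomorphism is \emph{pointed} if it sends a zero to a zero.

\begin{definition}\label{def:line}
Let $\X$ be a monoid stack over $R$.
\begin{enumerate}
\item A \emph{presentation} of $\X$ is a pointed homomorphism $N\to\X$ from an affine monoid scheme with zero which is a locally free cover. If $N=\Mm$, we call it a \emph{Teichm\"uller map}.
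\item We say that $\X$ \emph{satisfies the $\PP^1$ formula} if $\RG(\PP^1_{\X_k},\OO)\simeq k\oplus k[-2]$ for every algebraically closed field $k$ over $R$.
\item We say that $\X$ is a \emph{line} if it satisfies the $\PP^1$ formula and locally has a presentation with $N$ smooth with geometrically connected fibers.
\end{enumerate}
\end{definition}

A monoid stack with a presentation is $1$-truncated and has affine diagonal. In Construction \ref{constr} the ring $D$ is connected, so $0\in\Mm$ acts on the groupoid by a constant map. Thus $\tau$ is a Teichm\"uller map, and $\M(H,s)$ is a line by Proposition \ref{cohomology}.

\begin{lemma}\label{zero}
Let $N\to\X\leftarrow N'$ be pointed homomorphisms from monoid schemes with zero to a $1$-truncated monoid stack. Then $P=N\times_\X N'$ has a zero lying over $(0,0)$. If the two homomorphisms coincide, it is the identity arrow of $0$.
\end{lemma}

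\begin{proof}
Choose $e\in P(R)$ over $(0,0)$, taking the identity arrow in the second case. Multiplication by a zero of $\X$ identifies parallel arrows, so $ev=ev'$ whenever $v$ and $v'$ have the same image in $N\times N'$. Applying this to $ev$ and $e$ gives $e^2v=e^2$ for all $v$.
\end{proof}

\subsection{Covering a line by $\Mm$}

\begin{proposition}\label{cover}
Let $\pi:N\to\X$ be a presentation of a monoid stack which satisfies the $\PP^1$ formula. Let $\sigma:\Mm\to N$ be a pointed homomorphism for which $\OO(N)$ is weightwise finite, with Hilbert series $h$. Then:
\begin{enumerate}
\item $\tau=\pi\sigma$ is a Teichm\"uller map;
\item $\OO(N\times_\X N)$ is weightwise finite, with Hilbert series $h^2$;
\item over each geometric point $\Spec k$, the weight $0$ part of $\RG(\X_k^\times,\OO)$ is $k\oplus k[-1]$, and some power $x^m$ with $m>0$ descends along $\tau$ to $\X_k$.
\end{enumerate}
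\end{proposition}

\begin{proof}
Put $A=\OO(N)$ and $P=\Mm\times_\X N$, and let $N_\bullet$ be the \v Cech nerve of $\pi$. By Lemma \ref{zero}, all the graded rings $\OO(N_i)$ are connected. We first treat the case where $R=k$ is an algebraically closed field.

Let $C=\RG(\X,\OO)$ and $C'=\RG(\X^\times,\OO)$, graded by the action of $\Gm$ through $\tau$. Then $C$ has nonnegative weights and $C_0=k$. Exchanging the charts of $\PP^1_\X$ identifies the parts of its cohomology of weights $n$ and $-n$. Each cohomology group has dimension at most $1$, so only the weight $0$ occurs. By Mayer--Vietoris,
\[ C_n\simeq C'_n\quad(n>0),\qquad C'_0\simeq k\oplus k[-1]. \]

The stack $\X^\times$ is affine over $\X\times\X$, being the fiber of multiplication over $1$. It therefore satisfies the K\"unneth formula, so $H^0(C')$ is a Hopf algebra and $H^*(C')$ is a Hopf module over it. By the fundamental theorem of Hopf modules, $H^*(C')=H^0(C')\otimes V$, where $V$ is the space of invariants and in particular has weight $0$. Hence $V=k\oplus k[-1]$. Since $H^0(C')_0=k$, the homomorphism $\Gm\to\Spec H^0(C')$ has trivial cokernel. Thus $H^0(C')=k[x^{\pm m}]$ for some $m\ge0$. We conclude that either $C=k$, or $m>0$ and
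\begin{equation}\label{eq:HC}
H^*(C)=k[x^m]\otimes k[\eta]/(\eta^2),
\end{equation}
with $\eta$ of degree $1$ and weight $m$.

Next let $\F$ be a bounded $\Gm$-equivariant quasi-coherent complex on $\X$ such that $\F(N)$ has weights bounded below. We claim that
\[ \RG(\X,\F)\Lotimes_CA\longrightarrow\F(N) \]
is an equivalence. This is clear for $\F=U\otimes\OO$ with $U$ a complex of graded vector spaces. If $\F(N)$ has weights $\ge n$, then the cosimplicial object $\F(N_\bullet)$ is constant in weights $\le n$. So both sides vanish in weights $<n$, and there is a map $\F(N)_n\otimes\OO\to\F$ whose cone has weights $\ge n+1$ on $N$. Iterating proves the claim in each weight. Applying it to $\pi_*\OO$ and $\tau_*\OO$ gives
\begin{equation}\label{eq:EM}
\OO(N_1)\simeq A\Lotimes_CA,\qquad \OO(P)\simeq k[x]\Lotimes_CA .
\end{equation}

If $C=k$, then $N_1=N\times N$ and $\X$ is a point, contrary to the $\PP^1$ formula. So \eqref{eq:HC} holds, which proves (3). Each $C_n$ with $n>0$ is finite-dimensional with Euler characteristic $0$. The bar complex for \eqref{eq:EM} then shows that $\OO(N_1)$ has Hilbert series $h^2$. Moreover,
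\[ \Tor^{H^*(C)}(k[x],k)=k[x]/(x^m)\otimes\Tor^{k[\eta]/(\eta^2)}(k,k) \]
is concentrated in total degree $0$. Hence so is $\OO(P)\Lotimes_Ak\simeq k[x]\Lotimes_Ck$, and $\OO(P)$ is a free graded $A$-module.

Now let $R$ be arbitrary. The module $\OO(N_1)$ is projective over $A$, hence over $R$, and we have computed its ranks on fibers. So (2) follows from Lemma \ref{graded}(1). By Lemma \ref{graded}(2), the ring $\OO(P)=R[x]\otimes_A\OO(N_1)$ is weightwise finite and connected. Lemma \ref{graded}(3) now shows that $P\to N$ is a locally free cover, and (1) follows by descent.
\end{proof}

The next lemma shows that the proposition applies locally to every line.

\begin{lemma}\label{cocharacter}
Let $N$ be a smooth affine monoid scheme with zero and with geometrically connected fibers. Locally, there is a pointed homomorphism $\Mm\to N$ for which $\OO(N)$ is weightwise finite.
\end{lemma}

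\begin{proof}
We may assume that $R$ is noetherian. Let $I$ be the ideal of the zero. A point of $N$ which is a unit modulo a nilpotent ideal is a unit, since multiplication by it is then an automorphism. So the affine group scheme $N^\times$ is open in $N$, and is smooth.

Over a geometric point, $N$ is integral and $N^\times$ is the product of a torus $T$ and a unipotent group. If $I$ contained a nonzero $T$-invariant, it would contain a nonzero $N^\times$-invariant, which is absurd. Choose finitely many nonzero $T$-homogeneous generators of $I$. No monomial in them is invariant, so some cocharacter is positive on all their weights.

The scheme of cocharacters of $N^\times$ is smooth over $R$ \cite[XI, 4.2]{SGA3}. Locally, then, there is a cocharacter for which the finite projective module $I/I^2$ has positive weights. Every element of $1+I$ is a nonzerodivisor, as it is one on each fiber. Hence $\bigcap I^j=0$ by Krull's theorem. Since $I^j/I^{j+1}=\Sym^j(I/I^2)$, it follows that $I$ has positive weights and is weightwise finite.
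\end{proof}

\subsection{From monoids to formal groups}

\begin{proposition}\label{pairs}
Construction \ref{constr} is an equivalence from $\E$ to the stack of lines equipped with a Teichm\"uller map. It carries $\ind_d$ to the operation $\tau\mapsto\tau\psi_d$.
\end{proposition}

\begin{proof}
We construct the inverse. Let $\tau:\Mm\to\X$ be a Teichm\"uller map of a line, and put $\Gamma=\Mm\times_\X\Mm=\Spec D$, with source $x$ and target $y$. Let $G\subset\Gamma$ be the submonoid $x=1$, and let $\chi=y|_G$.

By Proposition \ref{cover}(3), some positive power of $\chi$ equals $1$ on each geometric fiber. In particular $\chi$ is a unit. Composition in $\Gamma$ is a monoid homomorphism, so for $g,g'\in G$ the composite of the arrows $g$ and $\chi(g)g'$ is the product $gg'$. It follows that $G$ is a group, that $\Gamma$ restricted to $x\in\Gm$ is the action groupoid of $G$ on $\Gm$, and that $\X^\times=\Gm/G$.

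As $D$ is projective over $R[x]$, we can write $D=\bigoplus F_nx^n\subset\OO(G)[x^{\pm1}]$ for an exhaustive multiplicative filtration of $\OO(G)$ with $F_0=R$ and projective graded pieces. These pieces have rank $1$ by Proposition \ref{cover}(2). The existence of the composition law gives \eqref{eq:leibniz}. Hence $F_n$ is a subrepresentation of $\OO(G)$, and $G$ acts on $F_n/F_{n-1}$ through $\chi^n$.

The Cartier dual of $G$ is thus $H=\colim\Spec F_n^\vee$, and $\chi$ defines a point $s\in H(R)$. If $I_i\subset\OO_H$ is the ideal of $is$, then
\begin{equation}\label{eq:kill}
I_0I_1\cdots I_n\ \text{ maps to zero in }F_n^\vee .
\end{equation}
As in Remark \ref{basis}, there is an $\ell>0$ with $\ell s=0$ on all fibers.

Suppose that $R=k$ is an algebraically closed field. By \eqref{eq:kill}, the points of $H$ are the finitely many multiples of $s$. So $\OO_H$ is a finite product of copies of a pro-artinian local ring $B$. Representations of $G$ are discrete $\OO_H$-modules, and $\RG(G,k)$ is the weight $0$ part of $\RG(\Gm/G,\OO)$. By Proposition \ref{cover}(3), in discrete $B$-modules we have $\Ext^1(k,k)=k$ and $\Ext^2(k,k)=0$. The first equality makes $B$ a quotient of $k[[z]]$ other than $k$, and the second then forces $B=k[[z]]$. Comparing dimensions in \eqref{eq:kill} gives $F_n^\vee=\OO_H/I_0\cdots I_n$.

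For general $R$, the image of $I_0$ in $F_{2\ell-1}^\vee$ is a finite projective $R$-module, and is a principal ideal on each fiber. By Nakayama's lemma it is principal Zariski locally on $R$. Lift a generator to $z\in I_0$. On a geometric fiber, $\Spec F_{2\ell-1}^\vee$ contains each point of $H$ with multiplicity at least $2$, so $z$ generates $I_0$ there. The elements $\zeta_0,\dots,\zeta_n$ are therefore a basis of $F_n^\vee$ on fibers, hence over $R$, and $\zeta_{n+1}$ maps to zero by \eqref{eq:kill}. This proves \eqref{eq:basis}. So $(H,s)\in\E(R)$ and $F_n=\OO(E_n)^\vee$, which says that $\Gamma$ is the groupoid of Construction \ref{constr}. The two constructions are now visibly inverse.

Replacing $\tau$ by $\tau\psi_d$ replaces $G$ by $\{(c,g)\in\Gm\times G:c^d=\chi(g)\}$, with the character $c$. Its dual is $\ind_d(H,s)$.
\end{proof}

\subsection{Maps out of $\Mm$}

It remains to compare different Teichm\"uller maps of one line.

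\begin{proposition}\label{ratio}
Let $\tau:\Mm\to\X$ be a Teichm\"uller map of a line, and let $\sigma:\Mm\to\X$ be any pointed homomorphism. There is a locally constant function $r:\Spec R\to\Q_{>0}$, compatible with base change, with the following property. For $a,b\ge1$, the anima of isomorphisms of homomorphisms $\sigma\psi_a\simeq\tau\psi_b$ is contractible if $r=b/a$, and is empty otherwise.
\end{proposition}

\begin{proof}
Let $(H,s)$ correspond to $\tau$. Let $P=\Mm\times_{\sigma,\X,\tau}\Mm$, with projections $u$ and $y$. The isomorphisms in question are the homomorphisms $w:\Mm\to P$ of \emph{bidegree} $(a,b)$, meaning that $uw=\psi_a$ and $yw=\psi_b$. We first find the homomorphisms from $\Gm$ to $P^\times=u^{-1}(\Gm)$, which sits in an extension
\[ 1\to G\to P^\times\xrightarrow{u}\Gm\to1 . \]
Since $\Hom(\Gm,G)=\Hom(H,\Z)=0$, such a homomorphism is determined by $a$.

Put $\widetilde H=\underline{\Hom}(P^\times,\Gm)$. The pushout of our extension along a character of $G$ is an extension of $\Gm$ by $\Gm$. This is a torus \cite[XVII, 7.1.1]{SGA3}, so its splittings form an \'etale $\Z$-torsor. Hence we have an extension $0\to\Z\to\widetilde H\to H\to0$ in which $\widetilde H\to H$ is \'etale. It has a unique homomorphic section $\epsilon$ over $\widehat H$. With $\ell$ as in Remark \ref{basis} we have $\ell H\subset\widehat H$. The formula $\tilde h\mapsto\ell\tilde h-\epsilon(\ell h)$ thus defines a homomorphism $\widetilde H\to\Z$ which is multiplication by $\ell$ on $\Z$. By the five lemma, $P^\times=\underline{\Hom}(\widetilde H,\Gm)$. Dualizing gives a homomorphism $\Gm\to P^\times$ of some bidegree $(\ell,b_0)$, and we put $r=b_0/\ell$. We may assume that $r$ is constant.

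By uniqueness, any $w:\Gm\to P^\times$ of bidegree $(a,b)$ satisfies $b=ra$. If $d$ divides $a$ and $b$, then $w$ maps $\mu_d$ into $\ker\chi\subset G$. This restriction is dual to a homomorphism $H\to\Z/d$ which kills $s$, so it is trivial, and $w$ factors through $\psi_d$. Therefore every bidegree with $b=ra$ occurs exactly once.

We have $r>0$. Indeed, on a geometric fiber $x^m$ descends to a function on $\X$ which vanishes at the zero. Its pullback along $\sigma\psi_\ell$ is a polynomial which vanishes at $0$ and equals $x^{b_0m}$ on $\Gm$.

Finally, let $w:\Gm\to P^\times$ have bidegree $(a,b)$ with $a,b>0$. We show that it extends to $\Mm$. Give $\OO(P)$ the $\Z$-grading defined by translation by $w$, so that $u$ has weight $a$. Let $o$ be the zero of $P$ from Lemma \ref{zero}. Composition with $o$ identifies $\Gamma_{x=0}$ with $P_{u=0}$. Since composition is a monoid homomorphism, we have
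\[ w(c)\cdot(\gamma\circ o)=(c^b\gamma)\circ(w(c)\,o)=(c^b\gamma)\circ o . \]
Hence $\OO(P)/u$ has nonnegative weights. A homogeneous element of $\OO(P)$ of negative weight is then divisible by every power of $u$. But $\OO(P)$ is projective over $R[u]$, so such an element is zero. Thus $w$ extends to a map $\Mm\to P$. The extension is unique and multiplicative, because $\Gm$ is schematically dense in $\Mm$.
\end{proof}

\subsection{The main result}

\begin{theorem}\label{main}
The map $\E/\N^\times\to\AbMon$ is fully faithful, and its essential image is the stack of lines. For $(H,s),(H',s')\in\E(R)$, there is an isomorphism of sheaves
\begin{equation}\label{eq:isom}
\Isom\bigl(\M(H,s),\M(H',s')\bigr)\simeq\coprod_{\gcd(a,b)=1}\Isom\bigl(\ind_a(H,s),\ind_b(H',s')\bigr).
\end{equation}
\end{theorem}

\begin{proof}
Let $f$ be a section of the left side. By Proposition \ref{ratio} there is, Zariski locally, a unique coprime pair $(a,b)$ with $f\tau\psi_a\simeq\tau'\psi_b$, and this isomorphism is unique. So \eqref{eq:isom} follows from Proposition \ref{pairs}.

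By Lemma \ref{cocharacter} and Propositions \ref{cover} and \ref{pairs}, the stack $\E$ surjects onto the stack of lines. Its fiber over $\X$ is the stack $\mathcal T$ of Teichm\"uller maps of $\X$, on which $d\in\N^\times$ acts by precomposition with $\psi_d$. We must show that $\mathcal T/\N^\times$ is a point, and we may assume that $\mathcal T$ has a section $\tau$. Proposition \ref{ratio} gives an equivariant map $r:\mathcal T\to\underline{\Q}_{>0}$. If $r(\sigma)=r(\sigma')$, then $\sigma\psi_a\simeq\sigma'\psi_a$ for some $a$. The same proposition, with $\sigma'$ in place of $\tau$, gives a unique isomorphism $\sigma\simeq\sigma'$. Hence $\mathcal T$ is an $\N^\times$-stable subsheaf of $\underline{\Q}_{>0}$. On sections, its action category is a disjoint union of directed posets, and any two sections locally have a common multiple. The quotient is therefore a point.
\end{proof}

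\section{The sphere}\label{sec:sphere}

\begin{definition}\label{def:Ssyn}
Let $\Sph^\Nyghat\subset\E$ be the substack where the order is everywhere $1$; it classifies formal groups with a section. Fix a prime $p$, and let $\Sph^\Nyg\subset\E$ be the substack where the order everywhere divides $p$. Let
\[ j_{\mathrm{HT}},\,j_{\mathrm{dR}}:\Sph^\Nyghat\to\Sph^\Nyg \]
be the inclusion and the map $\ind_p$, respectively. The first is the formal completion along the locus $s=0$, and the second is the inclusion of the open complement. We define $\Sph^\Syn$ to be their coequalizer. By Proposition \ref{pairs}, the monoid stack $\M(H,s)$ descends to $\Sph^\Syn$.
\end{definition}

\begin{theorem}\label{sphere}
The maps $\Sph^\Nyghat\to\AbMon$ and $\Sph^\Syn\to\AbMon$ are fully faithful.
\end{theorem}

\begin{proof}
Write $Y=\Sph^\Nyghat$ and $X=\Sph^\Nyg$. On the summand $(a,b)$ of \eqref{eq:isom}, the orders satisfy $am=bm'$. Over $Y$ this forces $(a,b)=(1,1)$, which proves the first claim. Over $X$ it allows only $(1,1)$, $(p,1)$ and $(1,p)$, so
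\[ X\times_{\AbMon}X=X\sqcup Y\sqcup Y . \]
On the other hand, $\Sph^\Syn$ is the pushout of the monomorphism $Y\sqcup Y\to X$ along the fold map. Hence $X\times_{\Sph^\Syn}X=X\sqcup Y\sqcup Y$ as well: this is clear for anima, and it is preserved by sheafification. The two descriptions are compatible, and $X\to\Sph^\Syn$ is surjective, so the second claim follows.
\end{proof}

We now compare $\M(H,s)$ with the monoid stack of \cite[Recollection 5.6]{LM}, which is the even stack of $\mathrm{TC}^-(\Sph[\N])$. As usual \cite{HRW}, it is computed by descent from even rings. Let $\T$ be the circle, and let $T^\bullet$ be the \v Cech conerve of $\mathrm{THH}(\Sph[\N])\to\Sph[\N]$. For $B=\mathrm{MU}^{\otimes n}$ with $n\ge1$, the pullback of the even stack to $\Spf\pi_{2*}B^{h\T}$ is the realization of
\begin{equation}\label{eq:even}
\Spf\pi_{2*}(B\otimes T^\bullet)^{h\T},
\end{equation}
with the monoid structure induced by the diagonal of $\N$.

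\begin{proposition}\label{TC}
Over $\Sph^\Nyghat$, this monoid stack is canonically isomorphic to $\M(H,s)$.
\end{proposition}

\begin{proof}
Over $\Spf\pi_{2*}B^{h\T}$, the pair $(H,s)$ is the Quillen formal group of $B$ with its tautological section. The tensor of $\N$ with a space $Z$ is $\coprod_n\Sym^nZ$. The pushout $*\sqcup_\T*$ is the sphere $\PP(1\oplus\lambda)$, where $\lambda$ is the standard character. Therefore $T^0=\Sph[\N]$ and
\[ T^1=\bigoplus_{n\ge0}\Sigma^\infty_+Z_n,\qquad Z_n=\Sym^n\PP(1\oplus\lambda)=\PP(1\oplus\lambda\oplus\dots\oplus\lambda^n). \]
By the projective bundle formula, the tautological line bundle identifies the Borel equivariant $B$-cohomology of $Z_n$ with $\OO(E_n)$. The Thom isomorphism and evenness show that $B\otimes\Sigma^\infty_+Z_n$ is, Borel equivariantly, a finite sum of even shifts of $B$. By duality, $\pi_{2*}(B\otimes\Sigma^\infty_+Z_n)^{h\T}=F_n$ as coalgebras.

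The product $Z_i\times Z_j\to Z_{i+j}$ is multiplication of polynomials. It pulls the tautological bundle back to the tensor product of the tautological bundles, so it induces the addition $E_i\times E_j\to E_{i+j}$. The two maps $T^0\to T^1$ come from the fixed points $\PP(1)$ and $\PP(\lambda^n)$, which give the points $0$ and $ns$ of $E_n$. Homotopy fixed points commute with direct sums after completion at the Euler class. So in simplicial degrees $\le1$, the object \eqref{eq:even} is $\Gamma\rightrightarrows\Mm$, with its identity section and monoid structure.

Since $B_*T^1$ is even and free over $B_*T^0$, the K\"unneth formula shows that \eqref{eq:even} is a groupoid. As in the proof of Proposition \ref{pairs}, its composition law is determined by its monoid structure where $x$ is invertible, hence everywhere. These identifications are natural in $B$, so they descend to $\Sph^\Nyghat$.
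\end{proof}

\section{Rings}\label{sec:rings}

\subsection{From $\Mm$ to $\Wbig$}

\begin{proposition}\label{witt}
Let $\RR$ be a ring stack over any ring, and let $\tau$ be a Teichm\"uller map of its multiplicative monoid. Then the anima of ring maps $\phi:\Wbig\to\RR$ extending $\tau$ is contractible.
\end{proposition}

\begin{proof}
For a ring $S$, let $A(S)$ be the semiring $\N[S]/([0])$ generated by its multiplicative monoid, and let $W^+(S)=1+TS[T]\subset\Wbig(S)$. As presheaves,
\[ A=\colim_n\A^n/\Sigma_n,\qquad W^+=\colim_n\Sym^n\A^1, \]
where $\A^n/\Sigma_n$ is the presheaf of sets of orbits. The ring $\Z[S]$ is the free animated ring on the monoid $S$. The group completion of $A(S)$ is its localization at the idempotent $1-[0]$. So $\tau$ extends uniquely to a semiring map $A\to\RR$.

By Lemma \ref{demazure} below, $\Map((W^+)^j,\RR)\to\Map(A^j,\RR)$ is an equivalence for all $j$. The anima of semiring maps is a limit of such mapping anima, namely an end over the theory of semirings. Hence the map extends uniquely to a semiring map $\phi^+:W^+\to\RR$.

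The map $\phi^+$ is $\Mm$-equivariant. So are the isomorphisms
\[ \phi^+(v+w)\simeq\phi^+(v)+\phi^+(w),\qquad\phi^+(vw)\simeq\phi^+(v)\phi^+(w), \]
where $\Mm$ acts diagonally on $(v,w)$, and acts on $\RR$ through $\tau$ and $\tau\psi_2$ respectively. By Lemma \ref{complete} below, $\phi^+$ extends to a map $\phi:\Wbig\to\RR$, and both isomorphisms extend. The structure isomorphism of $\phi^+$ for any polynomial operation is a composite of these and of those for $0$ and $1$, so it extends too.

Functions on $(\Wbig)^j$ are determined by their restrictions to $(W^+)^j$, and $\RR$ has affine diagonal. The extended isomorphisms are therefore unique, and they satisfy every identity which holds over $W^+$. As $\RR$ is $1$-truncated, they make $\phi$ a ring map. Any other ring map extending $\tau$ is equivariant, and is uniquely isomorphic to $\phi$ over $W^+$. By the same two arguments, this isomorphism extends uniquely to an isomorphism of ring maps.
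\end{proof}

In the two lemmas used above, we regard a map $Z\to\RR=\A^1/\Gamma$ as a locally free cover $P\to Z$ together with a cartesian map from its \v Cech nerve to that of $\tau$. The first lemma rests on a descent criterion of the kind studied by Lonergan \cite{Lo}. We include the proof for flat modules over an arbitrary base.

\begin{lemma}\label{demazure}
Let $\Sigma=\Sigma_n^j$ act on $X=(\A^n)^j=\Spec B$, and let $X/\Sigma$ be the presheaf of orbits. Then $\Map(\Spec B^\Sigma,\RR)\to\Map(X/\Sigma,\RR)$ is an equivalence.
\end{lemma}

\begin{proof}
We first show that pullback is an equivalence on flat modules. A flat module on $X/\Sigma$ is a flat equivariant $B$-module $K$ such that the stabilizer of every ring-valued point acts trivially on the pullback of $K$ to that point. Pullback is fully faithful, since $(B\otimes_{B^\Sigma}K_0)^\Sigma=K_0$ for flat $K_0$.

Given $K$, each simple transposition $s_i$ acts trivially on $K/(x_i-x_{i+1})K$. Let $\delta\in B^\Sigma$ be the discriminant. By Galois descent, $\End_{B^\Sigma}(B)$ acts on $K[1/\delta]$. The submodule $K$ is stable under $B$ and under the Demazure operators $(1-s_i)/(x_i-x_{i+1})$. These generate $\End_{B^\Sigma}(B)$, already over $\Z$ (\cite{De}; see also \cite[\S3]{La}). Since $B$ is finite free over $B^\Sigma$, Morita theory gives $K=B\otimes_{B^\Sigma}K_0$, and $K_0$ is flat by descent.

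This equivalence preserves tensor products and global sections. It therefore identifies flat affine schemes $P$ over the two bases, their \v Cech nerves, and the maps from these to affine schemes. Whether $P$ is a locally free cover, and whether a map of nerves is cartesian, can be checked after pullback along the faithfully flat map $X\to\Spec B^\Sigma$.
\end{proof}

\begin{lemma}\label{complete}
Let $\Mm$ act on $\RR$ through $\tau\psi_e$, with $e\ge1$. Restriction identifies the anima of equivariant maps $(\Wbig)^j\to\RR$ with that of equivariant maps $(W^+)^j\to\RR$.
\end{lemma}

\begin{proof}
Put $B=\OO((\Wbig)^j)$ and $B^{(n)}=\OO((\Sym^n\A^1)^j)$. The surjection $B\to B^{(n)}$ is an isomorphism in weights $\le n$. An equivariant map from $(W^+)^j$ is a compatible system of $\N$-graded covers $P^{(n)}\to\Spec B^{(n)}$ with cartesian maps of nerves. By Lemma \ref{graded}(2), $\OO(P^{(n)})\simeq B^{(n)}\otimes V$ as modules, where $V$ is the ring of functions on the fiber over $0$. The system stabilizes in each weight. Its graded limit is a $B$-algebra with underlying module $B\otimes V$, so it defines a locally free cover. The maps of nerves, the cartesian condition, and isomorphisms between such data all pass to the limit one weight at a time. This construction is inverse to restriction.
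\end{proof}

\subsection{Passable modules}

\begin{recollection}\label{LMfacts}
Let $R$ be $p$-nilpotent. An affine $W$-module scheme is \emph{$0$-passable} if it is invertible. It is \emph{$n$-passable} if it is an extension of $F_*M'$ by $L^\sharp$, where $M'$ is $(n-1)$-passable and $L^\sharp$ is the divided power hull of the origin in a line bundle. An $n$-passable module is $(n+1)$-passable. We use the following results of \cite{LM}.
\begin{enumerate}
\item[(a)] Affine $\Wbig$-module schemes are equivalent to affine group schemes with a connected grading. Pushforward along the Frobenius $F_p$ multiplies weights by $p$ (Lemma 1.2.4 and Remark 1.2.6). Passable modules are weightwise finite (Lemma 1.2.14).
\item[(b)] There is a class of maps $M\to W$ with $M$ passable, the \emph{polyfiltered Cartier--Witt divisors}. It contains the filtered Cartier--Witt divisors and is closed under $M\mapsto W\times_{F_*W}F_*M$ (Definition 1.3.3). A map with $M$ passable is in this class if it is so at every field-valued point (Lemma 1.3.10), and then $W/M$ comes from $\Z_p^\Syn$ (Lemma 1.3.8).
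\item[(c)] The map from $\Z_p^\Syn$ to ring stacks is fully faithful (Theorem 1.7.4).
\end{enumerate}
\end{recollection}

We need a pointwise form of \cite[Proposition 1.3.11]{LM}.

\begin{lemma}\label{passable}
Let $M$ be a weightwise finite $W$-module scheme over a $p$-nilpotent ring. If its geometric fibers are $n$-passable, then so is $M$.
\end{lemma}

\begin{proof}
Suppose $n=0$. On fibers, $\OO(M)$ is a graded polynomial ring with one generator in each weight $p^i$. Choosing generators one weight at a time, as in the proof of Lemma \ref{graded}(3), we get $\OO(M)=\Sym V$ with $V$ weightwise finite. Locally, then, $M$ has a point $v$ whose weight $1$ coordinate is a unit. The graded map $W\to M$ given by $w\mapsto wv$ is an isomorphism on fibers, so it is an isomorphism.

Suppose $n>0$. Let $B$ be the graded dual Hopf algebra of $\OO(M)$, and let $L$ be the line bundle $B_1$. On each fiber, the Hopf map $\Sym L\to B$ is dual to the given inclusion $\Ga^\sharp\subset M$. A connected graded Hopf algebra over a field is free over any Hopf subalgebra \cite[\S4]{MM}. So $B/LB$ is weightwise finite by Lemma \ref{graded}(3). Dualizing gives a sequence $L^\sharp\to M\to Q$ of weightwise finite graded group schemes, which is the given exact sequence on each fiber. The same two results show that $M\to Q$ is faithfully flat with weightwise finite kernel. This kernel is $L^\sharp$, since it is so on fibers.

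The weights of $\OO(Q)$ are divisible by $p$, so $Q=F_{p*}M'$ for a $\Wbig$-module $M'$ by Recollection \ref{LMfacts}(a). The idempotent which cuts out $W$ is fixed by $F_p$ and acts as the identity on $Q$. Thus $M'$ is a $W$-module, and we conclude by induction.
\end{proof}

\subsection{Ring structures on lines}

We first describe the map $\phi$ of Proposition \ref{witt} over a field.

\begin{lemma}\label{field}
Let $\RR$ be a ring stack over a field with multiplicative monoid $\M(H,s)$, where $(H,s)$ has order $m$. Then $\phi=\phi_1F_m$, where $F_m$ is the Frobenius of $\Wbig$ and $\phi_1$ extends a Teichm\"uller map of order $1$. The map $\phi_1$ identifies $\pi_0\RR$ with the quotient $\Ga$ of $\Wbig$ by the first coordinate, and $\pi_1\RR$ with the module $\Ga^\sharp$.
\end{lemma}

\begin{proof}
We have $(H,s)=\ind_m(\widehat H,0)$, so $\tau=\tau_1\psi_m$ with $\tau_1$ of order $1$. Uniqueness in Proposition \ref{witt} gives $\phi=\phi_1F_m$. On the groupoid of $\tau_1$ we have $x=y$, so $\pi_0\RR=\A^1$. The map $\Wbig\to\A^1$ induced by $\phi_1$ has weight $1$ and sends $[x]$ to $x$, so it is the first coordinate. Finally, $\pi_1(\RR,0)=\Spec D/x$. The ring $D/x$ has basis $b_n$ with $b_ib_j=\binom{i+j}{i}b_{i+j}$, and composition is given by $b_n\mapsto\sum b_i\otimes b_{n-i}$. So $\pi_1\RR$ is the graded group $\Ga^\sharp$, and the grading determines the action of $\pi_0\RR$.
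\end{proof}

\begin{theorem}\label{padic}
A ring stack $\RR$ over a $p$-nilpotent ring $R$ comes from an $R$-point of $\Z_p^\Syn$ if and only if its multiplicative monoid is a line. This line then lies in $\Sph^\Syn$. The resulting map $\Z_p^\Syn\to(\Sph^\Syn)_{\Spf\Z_p}$ is the stack of ring structures on $\M(H,s)$.
\end{theorem}

\begin{proof}
By Recollection \ref{LMfacts}(c) and Theorem \ref{sphere}, the first two assertions are local and together imply the third.

Suppose that $\RR=W/M$ for a filtered Cartier--Witt divisor. The map $W\to\RR$ is an $M$-torsor, so it is a presentation by Recollection \ref{LMfacts}(a). Every geometric fiber of $\RR$ is the Hodge or the de Rham ring stack. Its projective line therefore computes the Hodge or de Rham cohomology of $\PP^1$ \cite[\S\S2.5, 5.3]{Bh}, and the $\PP^1$ formula holds. By Proposition \ref{cover}, the composite $\Mm\to W\to\RR$ is a Teichm\"uller map, so the monoid is a line. Where the Rees parameter vanishes we have $\pi_0\RR=\Ga$, and the order is $1$. At the other geometric points, $W\to\RR$ is the composite of the Frobenius with $W\to W/p$, and the order is $p$. So the line comes from $\Sph^\Nyg$.

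Conversely, suppose that the monoid of $\RR$ is a line with a Teichm\"uller map $\tau$, and let $\phi:\Wbig\to\RR$ extend $\tau$. We have $\Wbig=\prod_{p\nmid n}W$, where the $n$th projection sends $[x]$ to $[x^n]$. Let $e_n$ be the corresponding idempotents. As $\RR^\times$ is open in $\RR$, the locus $U_n\subset\Spec R$ where $\phi(e_n)$ is a unit is open. At a point of order $m$, the map $\Wbig\to\pi_0\RR$ is the $m$th ghost coordinate, by Lemma \ref{field}. So $U_n$ is the locus where the prime-to-$p$ part of the order is $n$. These loci partition $\Spec R$, and we may assume that $\Spec R=U_n$.

Now $\phi$ factors through the $n$th projection. We get a ring map $W\to\RR$ whose restriction $\tau'$ to $\Mm$ satisfies $\tau=\tau'\psi_n$. The map $\tau'$ is affine and surjective, and $\tau'_*\OO$ is a summand of $\tau_*\OO$. So $\tau'$ is a Teichm\"uller map, whose order is everywhere a power of $p$. Replace $\tau$ by $\tau'$.

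Let $M$ be the fiber of $W\to\RR$. Since $\tau$ is surjective, $\RR=W/M$. The formula $(w,y)\mapsto(w-[y],y)$ gives a graded isomorphism
\[ W\times_\RR\A^1\simeq M\times\A^1 . \]
The left side is a locally free cover of $W$, with fiber $\Spec D/x$ over $0$. It is weightwise finite by Lemma \ref{graded}(2), and hence so is $M$.

Consider a field-valued point of order $p^j$. By Lemma \ref{field}, the map $W\to\RR$ at this point is the composite of the $j$th power of the Frobenius with a quotient map $W\to W/M_1$. Here $M_1$ is an extension of $VW\simeq F_*W$ by $\Ga^\sharp$. The induced endomorphism of $F_*W$ is $FV=p$, so $M_1\to W$ is a filtered Cartier--Witt divisor. At this point, therefore, $M$ is $(j+1)$-passable and $M\to W$ is polyfiltered. The order is bounded by Remark \ref{basis}, so $M$ is passable by Lemma \ref{passable}. Recollection \ref{LMfacts}(b) finishes the proof.
\end{proof}

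\begin{remark}
For a ring $A$, the stack $A^\Syn$ classifies $A$-algebra structures on the universal ring stack over $\Z_p^\Syn$. It is thus also the stack of $A$-algebra structures on the universal monoid stack over $(\Sph^\Syn)_{\Spf\Z_p}$.
\end{remark}

\begin{theorem}\label{rational}
Over a $\Q$-algebra, the anima of ring structures on a line is contractible. The stack of lines over $\Q$ is $\widehat\A^1/\Gm$.
\end{theorem}

\begin{proof}
Let $(H,s)\in\E(R)$. The group $\widehat H$ is uniquely divisible, so we can subtract a point of $\widehat H(R)$ from $s$ to obtain a torsion point $s_1$. Let $J=(z(is_1))$ for some $i$. Modulo $J^2$, the point $is_1$ is a torsion point of $\widehat H$, so it is zero and $J=J^2$. Hence the order is locally constant. Every line thus locally has a Teichm\"uller map of order $1$, which is unique by Proposition \ref{ratio}. So lines are classified by formal groups with a section. These are the pairs $(\widehat{L^\vee},t)$, with $L$ a line bundle and $t:L\to\OO$ nilpotent.

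Suppose that a line underlies a ring stack $\RR$, and take $\tau$ of order $1$. Argue as above with the decomposition $\Wbig=\prod\Ga$. We find that $\tau$ extends uniquely to a ring map $\Ga\to\RR$. Its fiber is a graded group scheme whose ring of functions has rank $1$ in each weight. In characteristic $0$ the powers of a nonzero primitive element are nonzero, so this fiber is a line bundle $L$. Thus $\RR=\Ga/L$ for a unique $t:L\to\OO$, which is nilpotent because the order is $1$.

Conversely, for any such $(L,t)$ the monoid of $\Ga/L$ is a line, since its geometric fibers are $\M(\widehat{\mathbb G}_{\mathrm a},0)$. Its group $G$ is $L$ with the law $a+b+t(a)b$, and $\chi(a)=1+t(a)$. The polynomial $\log(1+ta)/t$ identifies $(G,\chi)$ with $(L,\exp\circ\,t)$, which is dual to $(\widehat{L^\vee},t)$. Under the two descriptions, forgetting the addition is therefore the identity.
\end{proof}

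\section{Complements}\label{sec:complements}

The smoothness assumption in Definition \ref{def:line} does not exclude any flatly presented deformations of a line.

\begin{theorem}\label{rigid}
Let $R$ be an artinian local ring with residue field $k$. Let $\X$ be a monoid stack over $R$ which receives an affine faithfully flat homomorphism from a flat affine monoid scheme $N$. If $\X_k$ is a line, then so is $\X$.
\end{theorem}

\begin{proof}
After a flat local extension of artinian rings, we may assume that $k$ is algebraically closed and that $\X_k$ has a Teichm\"uller map $\tau_k$.

For an abstract monoid $Q$, write $\mathbf D(Q)$ for the spectrum of its monoid algebra. Let $N'$ be a flat affine monoid scheme over $R$. The dual $\OO(N')^\vee$ is a product of pro-artinian local rings \cite[VII$_{\mathrm B}$]{SGA3}. A homomorphism $\mathbf D(Q)\to N'$ is a decomposition of $1\in\OO(N')^\vee$ into orthogonal idempotents indexed by $Q$, compatible with the coproduct and counit. Such homomorphisms therefore lift uniquely from $k$ to $R$.

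Let $P=\Mm\times_{\X_k}N_k$, and let $Q$ be its monoid of characters. The local factors of $\OO(P)^\vee$ are indexed by $Q$, and this gives a homomorphic section $\mathbf D(Q)\to P$ of the canonical map $P\to\mathbf D(Q)$. So $\mathbf D(Q)$ is a retract of $P$ over $\Mm$, and it is faithfully flat over $\Mm$. The same then holds for $\mathbf D(Q)\to\Mm$ over $R$. The \v Cech nerve of this map has the form $\mathbf D(Q^\bullet)$. Over $k$ it maps to the \v Cech nerve of $N\to\X$, and this map lifts to $R$ by the previous paragraph. Its realization is a homomorphism $\tau:\Mm\to\X$ lifting $\tau_k$.

The map $\Mm\times_\X N\to N$ of flat affine $R$-schemes is a locally free cover modulo a nilpotent ideal, so it is a locally free cover. Hence so is $\tau$. The weight $0$ part of $\OO(\Mm\times_\X\Mm)$ is a flat $R$-algebra with special fiber $k$, so it equals $R$. Thus $\tau(0)$ is a zero, and $\tau$ is a Teichm\"uller map.
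\end{proof}

\begin{remark}[Lubin--Tate space]
Let $H_0$ be a formal group of finite height $n$ over a perfect field $k$ of characteristic $p$. By Theorems \ref{main} and \ref{rigid}, the deformations of $\M(H_0,0)$ among monoid stacks as in Theorem \ref{rigid} are the deformations of the pair $(H_0,0)$. They are prorepresented by $W(k)[[u_1,\dots,u_{n-1},t]]$, the Morava $E$-theory of $\mathbb{CP}^\infty$. None of them has a ring structure. Indeed, by Lemma \ref{field}, translation would identify the group $\pi_1(\M(H_0,0),1)$, which is the Cartier dual of $H_0$, with $\Ga^\sharp$.
\end{remark}

\begin{remark}[A syntomification over $\Z$]
The ring stacks whose multiplicative monoid is a line form a stack over $\Z$, whose definition involves neither a prime nor Witt vectors. By Theorems \ref{padic} and \ref{rational}, its $p$-completion is $\Z_p^\Syn$ for every $p$, and its generic fiber is the base $\widehat\A^1/\Gm$ of the completed Hodge filtration. It would be interesting to know whether its cohomology computes the motivic graded pieces of integral topological cyclic homology.
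\end{remark}

\appendix
\section{Graded modules}

\begin{lemma}\label{graded}
Let $A$ be a connected $\N$-graded $R$-algebra and $B$ an $\N$-graded $A$-module, and put $V=B/A_{>0}B$.
\begin{enumerate}
\item A projective $R$-module whose fibers have finite and locally constant dimension is finitely generated.
\item If $B$ is projective over $A$, then $V$ is projective over $R$, and any graded section $V\to B$ induces an isomorphism $A\otimes_RV\simeq B$.
\item Suppose that $A$ and $B$ are weightwise finite and that $B_k$ is free over $A_k$ at every geometric point. Then $V$ is weightwise finite and $B\simeq A\otimes_RV$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), we may assume that the module $K$ has constant rank $n$. Its localizations at primes are free of rank $n$, so the trace ideal of $\bigwedge^nK$ is the unit ideal. The finitely many elements of $K$ which occur in an expression for $1$ generate $K$ at every prime.

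For (2), the map is surjective by induction on the weight. Its kernel $K$ is a direct summand, so $K/A_{>0}K=0$ and $K=0$.

For (3), suppose that $V_i$ is projective for $i<n$, and choose sections in these weights. The map $(A\otimes V_{<n})_n\to B_n$ of finite projective modules is injective on fibers. It is therefore split injective, and its cokernel $V_n$ is finite projective. The claim follows by induction.
\end{proof}

\end{document}
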